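\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\E}{\mathbb E}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Carmichael numbers with restricted prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Carmichael number is a composite number $n$ that divides $a^n-a$ for every integer $a$. Alford, Granville and Pomerance proved in 1994 that there are infinitely many, and their argument has been adapted to draw the prime factors from various special sets. We show that no special structure is needed: any set of primes with a divergent reciprocal sum will do. We also show that infinitely many Carmichael numbers $n$ have at most $(\log\log\log n)^{3+\varepsilon}$ prime factors.
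\end{abstract}

\maketitle

\section{Introduction}

A composite number $n$ is a \emph{Carmichael number} if $a^n\equiv a\pmod n$ for all integers $a$. By Korselt's criterion, this happens exactly when $n$ is squarefree and
$$p-1\mid n-1\qquad\text{for every prime }p\mid n.$$
The least example is $561=3\cdot11\cdot17$.

Following a plan of Erd\H os \cite{E}, Alford, Granville and Pomerance \cite{AGP} proved that there are infinitely many. They find coprime integers $t$ and $L$ such that $1+td$ is prime for many divisors $d$ of $L$. Any product of two or more distinct such primes that is $1$ modulo $L$ is a Carmichael number, and such products exist when the group $(\mathbb Z/L\mathbb Z)^*$ has small exponent. It is now known that there are $x^{1-o(1)}$ Carmichael numbers up to $x$; see \cite{G} and the references there.

Which sets of primes can supply all the prime factors of a Carmichael number? Positive answers are known for primes in Beatty sequences \cite{BY}, in Chebotarev classes \cite{BGY}, in Piatetski-Shapiro sequences \cite{BBBSW}, and of the form $1+a^2+b^2$ \cite{BF}. These proofs depend on the distribution of the set in arithmetic progressions, and we know of no earlier result for an arbitrary set of positive relative density. Our first theorem says that size alone is enough.

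\begin{theorem}\label{thm:dense}
There is an absolute constant $c>0$ such that, for all large $x$, every set of at least $x/(\log x)^{1+c}$ primes up to $x$ has a subset whose product is a Carmichael number. In particular, if $\cA$ is a set of primes with $\sum_{p\in\cA}1/p=\infty$, then infinitely many Carmichael numbers have all their prime factors in $\cA$.
\end{theorem}

Thus, however the primes are colored with finitely many colors, there are infinitely many monochromatic Carmichael numbers. Our $c$ is small, so the theorem does not cover the thin sets of \cite{BBBSW,BF}.

One can also restrict the number $\omega(n)$ of prime factors. Let $C_k(x)$ count the Carmichael numbers $n\le x$ with $\omega(n)=k$. Granville and Pomerance \cite{GP} conjecture that $C_k(x)=x^{1/k+o(1)}$ for each $k\ge3$. The Hardy--Littlewood conjecture, applied to the families of Chernick \cite{C}, would give $C_k(x)\gg_k x^{1/k}/(\log x)^k$. The closest unconditional result is due to Larsen and Wright \cite{LW}: for every large $k$ there is at least one Carmichael number with $k$ prime factors. We prove a lower bound of the conjectured shape as soon as $k$ grows very slowly with $x$. Write $\log_j$ for the $j$-fold iterated logarithm.

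\begin{theorem}\label{thm:few}
Fix $\varepsilon>0$. For all large $x$ and all integers $k$ with $(\log_3x)^{3+\varepsilon}\le k\le\sqrt{\log x}$, we have
$$C_k(x)\ge\frac{x^{1/k}}{(\log x)^k}.$$
Moreover, infinitely many Carmichael numbers $n$ have $\omega(n)\le(\log_3n)^{3+\varepsilon}$.
\end{theorem}

Hence for every large $k$ there are more than $\exp\exp\exp(k^{1/3-\varepsilon})$ Carmichael numbers with exactly $k$ prime factors. For comparison, the numbers constructed in \cite{AGP,LW} have $\omega(n)=(\log n)^{1-o(1)}$. The conjecture for fixed $k$ remains open.

Both proofs keep the primes $1+td$ of \cite{AGP}, but neither asks for a group of small exponent. Instead we choose the prime factors of $L$ at random and then discard those that obstruct the congruence we want. The two theorems are proved independently in Sections 2 and 3, and Section 4 lists some open questions.

\section{The proof of Theorem \ref{thm:dense}}

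The letters $p$ and $\ell$ denote primes, and $P^+(n)$ is the largest prime factor of $n$. We need two known results. The first is from \cite{F}; for the second see \cite[Theorem 1.1]{AGP}.

\begin{theorem}[Fouvry]\label{thm:F}
There is a constant $\sigma\in(0,1/100)$ such that, for large $z$, there are $\gg z/\log z$ primes $\ell\le z$ with $P^+(\ell-1)>\ell^{2/3+10\sigma}$.
\end{theorem}

\begin{theorem}[van Emde Boas--Kruyswijk]\label{thm:EK}
In a finite abelian group $G$ of exponent $\lambda$, every sequence of at least $\lambda(1+\log|G|)$ elements has a nonempty subsequence with product $1$.
\end{theorem}

Put $u=\lceil1/\sigma\rceil$, and let $\cF_y$ be the set of primes $\ell\in(y,y^{1+\sigma}]$ counted in Theorem \ref{thm:F}. By partial summation, $\sum_{\ell\in\cF_y}1/\ell\gg1$ for large $y$. Say that $p$ has a \emph{cluster at $y$} if $p-1$ has exactly $u$ prime factors in $\cF_y$, counted with multiplicity. Let $z=\exp(\sqrt{\log x})$, and let $\cY$ be the set of numbers
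$$y=\exp\big((1+\sigma)^i(\log x)^{1/4}\big),\qquad i=0,1,2,\dots,$$
with $y^{1+\sigma}\le z$. Then $|\cY|\asymp\log_2x$, and the sets $\cF_y$ with $y\in\cY$ are disjoint.

\begin{lemma}\label{lem:cluster}
For some constant $c\in(0,1/2)$, all but $O(x/(\log x)^{1+2c})$ primes $p\le x$ have a cluster at some $y\in\cY$.
\end{lemma}

\begin{proof}
Let $a$ be the largest $z$-smooth divisor of $p-1$. By \cite[Theorem 07]{HT} we may ignore the primes with $a>x^{1/3}$, and we may also assume that $p>x^{1/3}$. For fixed $a$, sieve the integers $b\le x/a$ so that $b$ has no prime factor up to $z$ and $ab+1$ has none up to $x^{1/3}$. By \cite[Theorem 2.2]{HR}, the number of corresponding $p$ is
$$\ll\frac{x}{\varphi(a)\log z\log x}\ll\frac{x\log_2x}{a\log z\log x}.$$
The sum of $1/a$ over the $z$-smooth $a$ that give no cluster is
$$\prod_{\ell\le z}\Big(1-\frac1\ell\Big)^{-1}\prod_{y\in\cY}(1-\rho_y),\qquad
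\rho_y=\prod_{\ell\in\cF_y}\Big(1-\frac1\ell\Big)\sum_d\frac1d,$$
where $d$ runs over the products of $u$ primes from $\cF_y$. Now $\rho_y\gg(\sum_{\ell\in\cF_y}1/\ell)^u/u!\gg1$. So the product over $\cY$ is at most a fixed negative power of $\log x$, and the lemma follows.
\end{proof}

Let $\cA$ be a set of at least $x/(\log x)^{1+c}$ primes up to $x$. By the lemma, there is some $y\in\cY$ at which at least $x/(\log x)^2$ of them have a cluster. Fix this $y$ and put
$$M=y^{1/3-9\sigma},\quad w=\lfloor y^{1/3}\rfloor,\quad s=\lfloor y^\sigma\rfloor,\quad j=\lceil3uw\log y\rceil,\quad\beta=(\log x)^{-2u-2}.$$
Note that $\log x=y^{o(1)}$, so $\beta=y^{-o(1)}$.

Each $\ell\in\cF_y$ has the form $mr+1$ with $r=P^+(\ell-1)$ and $m\le M$. Split $\cF_y$ into classes according to $m$ and to the integer $h$ with $2^h<\ell\le2^{h+1}$. A class has at most $2^{h+1}/m$ members; call this bound its \emph{capacity}.

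A prime with a cluster at $y$ has the form $1+t\ell_1\cdots\ell_u$, where the $\ell_i$ lie in $\cF_y$ and $t$ has no prime factor in $\cF_y$. Once the classes of the $\ell_i$ are given, there are at most $x/2^{h_1+\dots+h_u}$ choices of $t$. So the product of the $u$ capacities, summed over all choices of the classes and of $t$, is at most
$$x\Big(\sum_{m,h}\frac2m\Big)^u\le x(\log x)^{2u}.$$
Hence we can fix $t$ and classes $\cL_1,\dots,\cL_u$ such that the number of tuples in $\cL_1\times\dots\times\cL_u$ with $1+t\ell_1\cdots\ell_u\in\cA$ is at least $\beta$ times the product of the capacities. These tuples form a proportion at least $\beta$ of all tuples, and
\begin{equation}\label{eq:class}
|\cL_i|\ge\beta y/M\qquad(1\le i\le u).
\end{equation}
For $\ell=mr+1\in\cF_y$ and $n$ coprime to $\ell$, let $\psi_\ell(n)=n^m\bmod\ell$. This is a homomorphism into a group of prime order $r$.

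\begin{lemma}\label{lem:switch}
There are a set $I\subset\cL_1\cup\dots\cup\cL_u$ with $u<|I|\le uw$, and a set $\cP\subset\cA$ of primes $1+t\ell_1\cdots\ell_u$ with the $\ell_i$ distinct members of $I$, having the following property. For every $\ell\in I$ and every $Z\subset\cP$ with $|Z|\le M^uy^3$, there are products $n,n'$ of two disjoint subsets of $\cP\setminus Z$, of total size at most $j$, such that
$$\psi_\ell(n)\ne\psi_\ell(n'),\qquad\psi_{\ell'}(n)=\psi_{\ell'}(n')\quad(\ell'\in I,\ \ell'\ne\ell).$$
\end{lemma}

\begin{proof}
Write $[w]=\{1,\dots,w\}$. For each index $v=(i,a)\in[u]\times[w]$ choose $\ell_v\in\cL_i$ uniformly and independently. By \eqref{eq:class}, the probability that two of these primes coincide is at most $(uw)^2M/(\beta y)=y^{-9\sigma+o(1)}$. For $\ba\in[w]^u$ put $p_\ba=1+t\prod_i\ell_{(i,a_i)}$. If $p_\ba\in\cA$, then it is a prime exceeding $y^u$, so it is coprime to every $\ell_v$.

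A \emph{box} is a set $B=B_1\times\dots\times B_u$ with $B_i\subset[w]$ and $|B_i|=s$. It \emph{uses} the indices $(i,a)$ with $a\in B_i$. Call $B$ \emph{rich} if at least $j$ distinct members of $\cA$ occur among the $p_\ba$ with $\ba\in B$. The expected proportion of $\ba\in B$ with $p_\ba\in\cA$ is at least $\beta$, so this proportion is at least $\beta/2$ with probability at least $\beta/2$. Since $\beta s^u/2\ge j$, each box is rich with probability at least $\beta/3$. Therefore, with probability at least $\beta/6$, a proportion at least $\beta/6$ of the boxes are rich.

Suppose that $B$ is rich and does not use $v$. Take $j$ distinct primes $p_\ba\in\cA$ from $B$. Since $2^j>y^{2uw}$, two different subsets of them have products with the same image under $\psi_{\ell_{v'}}$ for all $v'\ne v$. Cancel their common primes, and call the resulting products $n$ and $n'$. We make these choices by a fixed rule that depends only on the $\ell_{v'}$ with $v'\ne v$.

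Say that $(v,B)$ \emph{fails} if $\psi_{\ell_v}(n)=\psi_{\ell_v}(n')$. In that case $\ell_v$ divides the nonzero integer $n^m-n'^m$, where $m\le M$ is determined by the class of $\ell_v$. This integer is independent of $\ell_v$ and has at most $jM\log x$ prime factors above $y$. (Primes for which a given number has small order are counted in this way by Hooley \cite{H}.) So $(v,B)$ fails with probability at most
$$\frac{jM^2\log x}{\beta y}=y^{-18\sigma+o(1)}.$$
By Markov's inequality, we can fix the $\ell_v$ so that they are distinct, a proportion at least $\beta/6$ of the boxes are rich, and a proportion at most $y^{-10\sigma}$ of all pairs $(v,B)$ fail.

Call $v$ \emph{bad} if $(v,B)$ fails for a proportion more than $y^{-5\sigma}$ of the boxes. There are at most $uwy^{-5\sigma}$ bad indices. Let $I$ consist of the $\ell_v$ with $v$ not bad, and let $\cP$ consist of the $p_\ba\in\cA$ built from these primes. Take $\ell=\ell_v\in I$ and $Z$ as in the statement. The proportion of boxes that use a bad index, use $v$, fail with $v$, or contain some $\ba$ with $p_\ba\in Z$, is at most
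$$usy^{-5\sigma}+\frac sw+y^{-5\sigma}+M^uy^3\Big(\frac sw\Big)^u.$$
The last term is $O(y^{3-8\sigma u})=O(y^{-5})$, so the total is less than $\beta/6$. Any remaining rich box supplies $n$ and $n'$.
\end{proof}

Let $L$ be the product of the primes in $I$. Take one prime $p_0\in\cP$ and, for each $\ell\in I$, take $P^+(\ell-1)-1$ pairs $n,n'$ from Lemma \ref{lem:switch}, never using a prime twice. This requires at most $1+uwy^{1+\sigma}j\le y^2$ primes.

Let $N$ be the product of $p_0$ and one member of each pair. The choices made in the pairs for $\ell$ affect $\psi_\ell(N)$ and no other $\psi_{\ell'}(N)$. By the Cauchy--Davenport theorem, a product of $r-1$ two-element subsets of a group of prime order $r$ is the whole group. So we can arrange that $\psi_\ell(N)=1$ for all $\ell\in I$.

The lemma lets us repeat this $\lfloor M^uy\rfloor$ times with new primes. The resulting numbers $N$ are pairwise coprime, and they lie in the subgroup of $(\mathbb Z/L\mathbb Z)^*$ on which all $\psi_\ell$ are trivial. Only $u$ values of $m$ occur, so this subgroup has exponent at most $M^u$. Also $\log L\le y^{1/3+o(1)}$. By Theorem \ref{thm:EK}, some nonempty product $n$ of the numbers $N$ is $1$ modulo $L$.

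Each prime of $\cP$ is $1$ modulo $t$, and $\gcd(t,L)=1$, so $tL\mid n-1$. For each $p\mid n$, the number $p-1$ is a proper divisor of $tL$. Thus $n$ is composite, squarefree, and satisfies Korselt's criterion.

Finally, a set of primes with divergent reciprocal sum has at least $x/(\log x)^{1+c}$ members up to $x$ for arbitrarily large $x$. This remains true after finitely many members are removed, which gives the second assertion of Theorem \ref{thm:dense}.

\section{The proof of Theorem \ref{thm:few}}

We now reassign the parameters. Assume that $\varepsilon\le1/2$, let $\theta=\varepsilon/100$, and put
\begin{gather*}
w=\lfloor\log_2x\,(\log_3x)^2\rfloor,\qquad Y=w^4,\qquad b=\lceil2w/\log w\rceil,\qquad u=\lfloor\theta w/2\rfloor,\\
q=\lceil80\theta^{-1}\log w\rceil,\qquad\alpha=1/(6\log x),\qquad\delta=q^{-1-20\theta}.
\end{gather*}
Implied constants may depend on $\varepsilon$. Note that $\log w\sim\log_3x$, and that $k$ and $\alpha^{-q}$ are both $e^{o(w)}$.

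By the Landau--Page theorem (see \cite[Chapters 14 and 20]{D}), there is a prime $\ell_0=\ell_0(x)$ such that
\begin{equation}\label{eq:page}
\pi(X;n,a)\sim\frac X{\varphi(n)\log X}
\end{equation}
uniformly for $\exp(\frac12\sqrt{\log x})\le X\le x$, $n\le\exp((\log x)^{1/10})$, $\ell_0\nmid n$ and $\gcd(a,n)=1$.

\begin{lemma}\label{lem:L}
There is a set $\cL$ of $w$ primes in $(Y/2,Y]\setminus\{\ell_0\}$, with product $L$, such that
\begin{enumerate}
\item[(i)] for $\ell\in\cL$, the number $(\ell-1)/2$ has no prime factor up to $(\log Y)^2$;
\item[(ii)] for distinct divisors $d,d'$ of $L$, fewer than $b$ primes $\ell\in\cL$ satisfy $d\equiv d'\not\equiv0\pmod\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the fundamental lemma of the sieve and the Bombieri--Vinogradov theorem, $\gg Y/(\log Y)^2$ primes in the range satisfy (i), so at least $w^3$ do. Choose $\ell_1,\dots,\ell_w$ independently from them. They are distinct with probability at least $1-1/w$.

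If (ii) fails, there are disjoint $U,U',B\subset[w]$ with $|B|=b$ such that every $\ell_i$ with $i\in B$ divides the nonzero integer $\prod_U\ell_i-\prod_{U'}\ell_i$. That integer has at most $2w$ prime factors above $Y/2$. So this event has probability at most $4^w(2/w^2)^b\le(4/e^2)^w=o(1)$.
\end{proof}

For $I\subset\cL$, let $L_I$ be the product of the primes in $I$. Let $G_I=(\mathbb Z/L_I\mathbb Z)^*=\prod_{\ell\in I}G_\ell$, let $H_I$ be its subgroup of squares, and let $S_I=G_I/H_I=\{\pm1\}^I$. For disjoint $I,O\subset\cL$, the set
$$Q(I,O)=\{L_Od:d\mid L_I\}$$
is a \emph{face} of dimension $|I|$. When a face is given, we write $N=\cL\setminus O$.

\begin{lemma}\label{lem:degenerate}
Let $Q$ be a face of dimension $u$, and let $\bd=(d_1,\dots,d_{2q})$ be uniform in $Q^{2q}$. Let $\Delta$ be the set of $\ell\in N$ for which no nonzero class modulo $\ell$ contains $d_i$ for exactly one $i$. Then $\E\,Y^{|\Delta|}\le e^{200w}$.
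\end{lemma}

\begin{proof}
Fix $B\subset N$ of size $s\ge24b$. Consider the pairs $(i,\ell)$ with $\ell\in B$ and $\ell\nmid d_i$. Call such a pair \emph{old} if $d_i\equiv d_j\pmod\ell$ for some $j<i$, and \emph{new} otherwise. Call $i$ \emph{regular} if it occurs in at least $s/3$ pairs, fewer than $b$ of which are old.

Condition on $d_1,\dots,d_{i-1}$. By Hoeffding's inequality, $i$ occurs in fewer than $s/3$ pairs with probability at most $e^{-s/18}$. By Lemma \ref{lem:L}(ii), $b$ old pairs and their matching indices $j$ determine $d_i$. So at most $\binom wb(2q)^b=e^{o(w)}$ values of $d_i$ give $b$ or more old pairs. Hence $i$ is irregular with probability at most
$$e^{-s/18}+2^{-u}e^{o(w)}\le e^{-\theta s/4}.$$

If $B\subset\Delta$, there are at least as many old pairs as new ones. The excess of new over old pairs is at least $s/3-2b\ge s/4$ at a regular index, and at least $-s$ at any index. So at least $2q/5$ indices are irregular. This has probability at most $2^{2q}e^{-\theta sq/10}\le Y^{-s}$. Summing over $B$ gives $\E\,Y^{|\Delta|}\le Y^{24b}+2^w\le e^{200w}$.
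\end{proof}

For $t>Y$ coprime to $L$, let
$$D_t=\{d\mid L:\ \omega(d)\le2w/3,\ 1+td\text{ is prime}\}.$$
For $E\subset D_t$, let $\Pi(E)$ be the set of products of $q$ distinct primes $1+td$ with $d\in E$. The next lemma averages over $t$. Larsen and Wright \cite{LW} also use such an average, together with a condition like (i), to keep their primes out of proper cosets.

\begin{lemma}\label{lem:good}
Outside at most $e^{-w}\varphi(L)$ reduced classes modulo $L$, every $t$ as above has the following property. If $Q$ is a face of dimension $u$ and $E\subset D_t\cap Q$ has $|E|\ge\alpha|Q|/2$, then the images of $\Pi(E)$ in $G_N$ and $S_N$ have densities at least $e^{-211w}q^{-|N|}$ and $e^{-\theta w/50}$, respectively.
\end{lemma}

\begin{proof}
Fix $Q$, and put $f_\bd(t)=\prod_{i\le2q}(1+td_i)$. Let $\kappa(t)$ be the proportion of $\bd\in Q^{2q}$ with
\begin{equation}\label{eq:collision}
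\prod_{i\le q}(1+td_i)\equiv\prod_{i>q}(1+td_i)\pmod{L_N}.
\end{equation}
For $B\subset N$, use the Jacobi symbol to define
$$\kappa_B(t)=\E_\bd\leg{f_\bd(t)}{L_B}=\Big(\E_{d\in Q}\leg{1+td}{L_B}\Big)^{2q}\in[0,1].$$
If $\ell\in N\setminus\Delta$, then $f_\bd$ has a simple root modulo $\ell$. So the two sides of \eqref{eq:collision} are distinct polynomials modulo $\ell$, and they agree at no more than $q$ points. Also, by Weil's bound, the mean of $\big(\frac{f_\bd(t)}\ell\big)$ over $t\in G_\ell$ is at most $2q\sqrt\ell/(\ell-1)\le Y^{-1/3}$ in absolute value. For $t$ uniform in $G_\cL$, the Chinese remainder theorem and Lemma \ref{lem:degenerate} now give
$$\E_t\,\kappa(t)\le e^{200w}q^{|N|}/|G_N|,\qquad\E_t\,\kappa_B(t)\le e^{200w}Y^{-|B|/3}.$$
The sum of $\kappa_B(t)$ over $|B|\ge w/\sqrt{\log w}$ therefore has mean at most $e^{-10w}$, and there are only $e^{o(w)}$ smaller sets $B$. By Markov's inequality, outside an event of probability $2e^{-10w}$,
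\begin{equation}\label{eq:kappa}
\kappa(t)\le e^{210w}q^{|N|}/|G_N|,\qquad\sum_{B\subset N}\kappa_B(t)\le e^{\theta w/100}.
\end{equation}
There are at most $3^w$ faces, so we may assume \eqref{eq:kappa} for all of them.

The set $E$ has at least $e^{-o(w)}|Q|^q$ ordered $q$-tuples of distinct elements. At most $\kappa(t)|Q|^{2q}$ pairs of these tuples give the same element of $G_N$. The number of pairs that give the same element of $S_N$ is at most
$$\sum_{\bd\in Q^{2q}}\prod_{\ell\in N}\frac12\Big(1+\leg{f_\bd(t)}\ell\Big)=\frac{|Q|^{2q}}{|S_N|}\sum_{B\subset N}\kappa_B(t).$$
Both assertions follow from the Cauchy--Schwarz inequality.
\end{proof}

Fix $t$ with the property in Lemma \ref{lem:good} and with $|D_t|\ge\alpha2^w$. A \emph{packet} is a subset of $D_t$ with at most $2^u$ elements. Let $J\subset I\subset\cL$. We call a packet $E$
\begin{itemize}
\item \emph{$G$-thick on $(I,J)$} if the image of $\Pi(E)$ in $G_I$ contains more than $\delta^{|J|}|G_J|$ elements that agree on $I\setminus J$;
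\item \emph{$S$-thick on $(I,J)$} if the image of $\Pi(E)$ in $S_I$ contains more than $0.9^{|J|}|S_J|$ elements that agree on $I\setminus J$.
\end{itemize}

\begin{lemma}\label{lem:prune}
There are a face $Q(I,O)$ with $|I|\ge\theta w$ and a set $D\subset D_t\cap Q(I,O)$ with $|D|\ge\alpha2^{|I|}/2$ having the following property. For every nonempty $J\subset I$, every $Z\subset D$ with $|Z|\le k2^u$, and each of the two kinds of thickness, some packet in $D\setminus Z$ is thick of that kind on $(I,J_0)$ for some $J_0\subset J$ with $|J_0|\ge\theta|J|$.
\end{lemma}

\begin{proof}
Suppose not. Start with $I_1=\cL$, $O_1=\emptyset$ and $D^{(1)}=D_t$. At step $i$, the property fails for $Q(I_i,O_i)$ and $D^{(i)}$, with some $J_i$, some $Z_i$ and some kind of thickness. Put $I_{i+1}=I_i\setminus J_i$.

If $|I_{i+1}|\ge\theta w$, split $Q(I_i,O_i)$ into faces $Q(I_{i+1},\cdot)$. Let $Q(I_{i+1},O_{i+1})$ be one in which $D^{(i)}\setminus Z_i$ has the greatest density, and let $D^{(i+1)}$ be the part of $D^{(i)}\setminus Z_i$ inside it. Otherwise, put $h=i$ and stop. Each step lowers the density by at most $k2^{u-\theta w}$, and there are at most $w$ steps. So the density stays above $\alpha/2$, and the process is well defined.

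Split $Q(I_h,O_h)$ into faces of dimension $u$. In one of them, say $Q=Q(I,O)$, the set $E=Q\cap(D^{(h)}\setminus Z_h)$ has density at least $\alpha/2$. Then $E$ is a packet contained in every $D^{(i)}\setminus Z_i$. Since $E$ is nonempty, $|O|\le2w/3$, so $|N|\ge w/3$.

Call step $i$ \emph{effective} if $|J_i\cap N|\ge\theta|J_i|$. At such a step, $E$ is not thick of the relevant kind on $(I_i,J_i\cap N)$. Let $n_G$ and $n_S$ be the sums of $|J_i\cap N|$ over the effective steps of the two kinds. The other steps and the set $I_{h+1}$ account for at most $2\theta w$ primes of $N$, so
$$n_G+n_S\ge|N|-2\theta w.$$

Every member of $\Pi(E)$ is $1$ modulo $L_O$. So two members that agree on $I_{i+1}$ agree on $I_i\setminus(J_i\cap N)$. Count the images of $\Pi(E)$ by specifying their coordinates on $I_{h+1},J_h,\dots,J_1$ in turn. We find that their densities in $G_N$ and $S_N$ are at most $\delta^{n_G}$ and $0.9^{n_S}$.

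Lemma \ref{lem:good} now gives $n_S\le\theta w$, whence $n_G\ge(1-9\theta)|N|$. It also gives $\delta^{n_G}\ge(e^{633}q)^{-|N|}$. Thus $q^{(1+20\theta)(1-9\theta)}\le e^{633}q$, which is false for large $x$.
\end{proof}

The next proof combines a standard regularization of trees, as in \cite{Bo}, with an iteration modeled on the partial coloring method of Beck \cite{Be}.

\begin{lemma}\label{lem:cover}
With $I$ and $D$ as in Lemma \ref{lem:prune}, every class in $G_I$ contains a product of exactly $k$ distinct primes $1+td$ with $d\in D$.
\end{lemma}

\begin{proof}
Put $\gamma=(\delta/2)^{1+\theta}$ and $m=\lceil8/(\theta^2\gamma)\rceil$, so that $m\ll q^{1+22\theta}$. For $J\subset I$ we regard $H_J$ as a subgroup of $G_I$. Fewer than $k$ packets will be used, so Lemma \ref{lem:prune} lets us take them pairwise disjoint.

First let $E$ be $G$-thick on $(I,J_0)$, and put $n=|J_0|$. Keeping the most frequent sign pattern, we find $g\in G_I$ and $F\subset H_{J_0}$ such that $|F|>\delta^n|H_{J_0}|$ and $gF$ lies in the image of $\Pi(E)$. Say that $f\in F$ \emph{branches} at $\ell$ if the members of $F$ that agree with $f$ at all smaller primes take at least $\gamma|H_\ell|$ values at $\ell$.

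Go through $J_0$ in decreasing order. At each $\ell$, retain either the members of the current set $F$ that branch at $\ell$ or those that do not, whichever are more numerous. Whether $f$ is retained depends only on its coordinates before $\ell$, so branching at $\ell$ and at larger primes is unchanged. At the end there is a set $R\subset J_0$ such that every remaining $f$ branches at exactly the primes in $R$. Counting these $f$ gives $(\delta/2)^n\le\gamma^{n-|R|}$, so $|R|\ge\theta n/2$.

Now let $J\subset I$ be nonempty. Applying this to $m$ packets from Lemma \ref{lem:prune}, we get sets $F_i\subset H_J$ and $R_i\subset J$ with $|R_i|\ge\theta^2|J|/2$. Let $J'$ be the set of primes lying in at least $\theta^2m/4\ge2/\gamma$ of the $R_i$. Then $|J'|\ge\theta^2|J|/4$.

We claim that $F_1\cdots F_m$ projects onto $H_{J'}$. Choose the elements $f_i\in F_i$ one coordinate at a time, in increasing order. At $\ell\in J'$, let $A_i\subset H_\ell$ be the set of values still available to $f_i$, and let $K$ be the stabilizer of $A_1\cdots A_m$. If this product is not $H_\ell$, then $|K|\le|H_\ell|/(\log Y)^2\le\gamma|H_\ell|/2$ by Lemma \ref{lem:L}(i). But then Kneser's theorem gives
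$$|A_1\cdots A_m|\ge|K|+\sum_i\big(|A_iK|-|K|\big)>\frac2\gamma\cdot\frac\gamma2|H_\ell|=|H_\ell|,$$
which is impossible. So any value can be obtained at $\ell$, proving the claim.

Carry out this construction with $J=I$, then with $J$ replaced by $J\setminus J'$, and so on. After $O(\log w)$ rounds, $J$ is empty. Apart from the fixed factors $g$, each round lets us prescribe the coordinates in its set $J'$ without changing those prescribed earlier. Hence, taking one member of $\Pi(E)$ for each of $O(m\log w)$ packets $E$, we obtain a full coset of $H_I$.

The signs are treated in the same way, with one $S$-thick packet in each round. Since $\sum_{i\le n/5}\binom ni\le1.8^n$, the Sauer--Shelah lemma shows that a subset of $\{\pm1\}^n$ with more than $1.8^n$ elements projects onto all patterns on some set of at least $n/5$ coordinates. So each round prescribes the signs at a proportion at least $\theta/5$ of the remaining primes, and $O(\log w)$ further packets give all of $S_I$.

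Together these packets give all of $G_I$. Every product formed uses the same number $k_0$ of primes, and $k_0\ll qm\log w\ll q^{3+22\theta}=o(k)$. Since $|D|>k2^u+k$, we can multiply by $k-k_0$ fixed primes from outside the packets.
\end{proof}

Let $n$ be a product from Lemma \ref{lem:cover} with $n\equiv1\pmod{L_I}$. Each prime factor $p$ of $n$ satisfies $tL_O\mid p-1$ and $p-1\mid tL_OL_I$. As $\gcd(tL_O,L_I)=1$, it follows that $n$ is a Carmichael number.

It remains to count the admissible $t$. Put $T=x^{1/k}/(3L)$ and take $t\in(T,2T]$, so that $\sqrt x\le T^k\le n\le x$. For each $d\mid L$, at least $\prod_{\ell\in\cL}(\ell-2)\sim\varphi(L)$ reduced classes $t\bmod L$ have $\gcd(1+td,L)=1$. Apply \eqref{eq:page} with modulus $dL$, noting that $\varphi(dL)=d\varphi(L)$. We see that at least $(1+o(1))T/\log x$ values of $t$ coprime to $L$ make $1+td$ prime. At least half of the divisors of $L$ have $\omega(d)\le2w/3$, so
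$$\sum_{\substack{T<t\le2T\\\gcd(t,L)=1}}|D_t|\ge2\alpha2^wT.$$
Hence $|D_t|\ge\alpha2^w$ for at least $\alpha(T-1)$ values of $t$. Lemma \ref{lem:good} excludes at most $2e^{-w}T=o(\alpha T)$ of them.

A given $n$ arises from at most $2^w$ values of $t$, since $t=(P^+(n)-1)/d$ for some $d\mid L$. As $\log L\le4w\log w$, we conclude that
$$C_k(x)\ge\frac{\alpha T}{2^{w+1}}\ge x^{1/k}\exp\big(-5\log_2x\,(\log_3x)^3\big)\ge\frac{x^{1/k}}{(\log x)^k}.$$
The last assertion of Theorem \ref{thm:few} follows on replacing $\varepsilon$ by $\varepsilon/2$, taking the least permitted $k$, and recalling that $n\ge\sqrt x$.

\section{Further problems}

How large can $c$ be in Theorem \ref{thm:dense}? Is every $c<1$ permitted? A value $c>1$ should be hard to reach, since it would conjecturally cover the primes $p$ for which $(p-1)/2$ is also prime, and no two of those shifted primes share an odd factor. For a set of primes of positive relative density, are there $x^{1-o(1)}$ Carmichael numbers up to $x$ composed of its members? Can they be taken to have few prime factors?

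It would also be interesting to lower the exponent $3$ in Theorem \ref{thm:few} to $1$. Our argument covers the whole group $G_I$ with products of $k$ out of at most $2^{|I|}$ primes, which forces $k\gg\log w\sim\log_3x$. A proof for bounded $k$ will need a different idea.

\end{document}
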